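\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}

\begin{document}

\title{Conductance of Long Samples at the\\ Integer Quantum Hall Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The scaling theory of the integer quantum Hall transition assumes that a critical sample of any fixed shape has a conductance of order unity. For the Chalker-Coddington network the lower half of this assumption is derived up to logarithmic factors. An exact inequality bounds the mean conductance of a long, narrow sample in terms of the conductivity of short, wide ones. It is a quantum counterpart of the Russo-Seymour-Welsh theorem and holds for every distribution of the node parameters. At the self-dual point it gives, for an infinite sequence of widths $W$ and all lengths $L$, a mean conductance of at least $(\ln W)^{-3-600L/W}$. The corresponding decay length on a cylinder is at least $W/(600\ln\ln W)$. If the critical conductivity is bounded, estimates of the same form hold for all large widths. It follows that the scaling amplitude of this decay length cannot vanish, whether corrections to scaling fall off as a power or only as an inverse logarithm.
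\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Since the experiment of von Klitzing, Dorda, and Pepper (1980) it has been known that the Hall conductivity of a disordered two-dimensional electron gas passes from one quantized value to the next in narrow steps. The evidence that each step is a critical point was collected by Huckestein (1995). At the center of that account stands the scaling law
\begin{equation}
  \lambda_M = M\,\Lambda(M/\xi)
  \label{scalinglaw}
\end{equation}
for the localization length on a cylinder of circumference $M$. Fits to numerical data gave the exponent $\nu=2.35\pm0.03$ of the bulk length $\xi$, the amplitude $\Lambda_c=\Lambda(0)=1.14\pm0.02$, and corrections decaying like $M^{-0.38}$. Later simulations moved $\nu$ to about $2.6$ (Slevin and Ohtsuki, 2009). Mu, Saberi, and Zirnbauer (2026) report corrections that decay only like the inverse logarithm of the size.

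All of these analyses presuppose that the critical system has no length scale. A sample of fixed shape should keep a finite conductance as it grows, and the decay length along a cylinder should be proportional to the circumference. For planar percolation the corresponding statement is the theorem of Russo (1978) and of Seymour and Welsh (1978): if squares are crossed with finite probability, so are long rectangles. The mapping of Gruzberg, Ludwig, and Read (1999) carries this theorem over to the spin quantum Hall effect. For the integer effect no such mapping is known, and the correlation inequalities of percolation theory are not available.

The rigorous literature deals with other questions. Germinet, Klein, and Schenker (2007) proved that Landau bands contain energies without dynamical localization, and Panati, Rojas-Molina, and Rossi (2026) treated Chern insulators. For the network of Chalker and Coddington (1988), Asch, Bourget, and Joye (2010; 2012) proved localization on cylinders, and in the plane far from the transition. Topological arguments force some current through a critical sample, but they allow it to take the shortest way across. To reach a long sample one has to join conducting pieces. Joining two pieces of width $W$ along a prescribed line costs a factor of order $1/W$. This gives a conductance bound that vanishes as a power of the size, and a decay length $M/\ln M$.

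In this paper the cost of a junction is reduced from a power of $W$ to a power of $\ln W$. We use the representation of the mean conductance by positive weights due to Bettelheim, Gruzberg, and Ludwig (2012). The position of each junction is left free, and the resulting overcounting is controlled by the conductivity itself. The decomposition involved is that of self-avoiding walks into bridges (Hammersley and Welsh, 1962; Kesten, 1963). Our use of current conservation resembles the use of an exact identity for such bridges by Duminil-Copin and Smirnov (2012). The counting of junctions parallels that of points of increase of a random walk (Peres, 1996). No scaling hypothesis and no conformal invariance are assumed. The results concern the mean conductance, and they do not determine $\nu$.

Section~\ref{sec:model} defines the network and its conductances, and Sec.~\ref{sec:fss} states the results. Section~\ref{sec:pictures} develops the positive representation. In Sec.~\ref{sec:long} it is applied to long samples. Section~\ref{sec:conc} compares the bounds with the scaling theory and lists what remains open. The topological input is proved in the Appendix.

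\section{Network Model}
\label{sec:model}

\subsection{Nodes and Links}

The nodes are the points $(i,j)$ of the square lattice, where $i$ labels columns and $j$ labels rows. A node is even or odd according to the parity of $i+j$. Horizontal links point into even nodes and vertical links into odd nodes. Every node then has two incoming and two outgoing links, and an electron turns either left or right. The scattering matrix of node $v$ is
\begin{equation}
  s_v = D_v
  \begin{pmatrix}\sqrt{R_v}&\sqrt{1-R_v}\\ \sqrt{1-R_v}&-\sqrt{R_v}\end{pmatrix}
  D_v',
  \label{node}
\end{equation}
with the diagonal entries belonging to left turns. The $R_v$ are independent, with an arbitrary common distribution on $[0,1]$. The diagonal unitary matrices $D_v$ and $D_v'$ contain independent uniform phases. Each link $e$ carries a further independent uniform phase factor $z_e$. The matrices $D_v$, $D_v'$ could be absorbed into the $z_e$; we keep them so that the signs in Eq.~(\ref{node}) play no role. An overbar denotes the disorder average.

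Constant $R_v$ gives the model of Chalker and Coddington (1988). Random $R_v$ gives the generalization studied by Lee, Wang, and Kivelson (1993). We call the network \emph{self-dual} if $R_v$ and $1-R_v$ have the same distribution. For constant $R_v$ this is the point $R_v=1/2$.

\subsection{Symmetries}

We need three properties of the ensemble.

(i) It is invariant under translations that preserve the parity of the nodes, and under rotations by $90^\circ$ about the center of a plaquette.

(ii) The map $(i,j)\mapsto(i+\delta,k+1-j)$ with $\delta+k$ even exchanges even and odd nodes and thus reverses every link. Time reversal, which transposes the $s_v$, restores the orientation. Each of the two steps interchanges left and right turns, so their combination leaves the ensemble invariant.

(iii) Reflection in a column of nodes preserves the orientation and interchanges left and right turns. It is a symmetry of a self-dual ensemble.

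\subsection{Conductances}

A sample is a finite set $\Omega$ of nodes. Links with both ends in $\Omega$ are internal, and links with one end in $\Omega$ are leads. The matrix $S_{ba}$ gives the amplitude in the outgoing lead $b$ for unit amplitude in the incoming lead $a$.

For a rectangle with $W$ columns and $L$ rows the mean Landauer conductance, in units of $e^2/h$, is
\begin{equation}
  g(W,L)=\sum_{a\in{\rm bottom}}\ \sum_{b\in{\rm top}}\overline{|S_{ba}|^2}.
  \label{landauer}
\end{equation}
Current that reaches the leads on the left or right side is lost. Identifying these sides gives a cylinder of even circumference $M$ with mean conductance $g_{\rm cyl}(M,L)$. Its decay length $\xi_M$ is defined by
\begin{equation}
  \xi_M^{-1}=\limsup_{L\to\infty}\Bigl[-\frac1L\ln g_{\rm cyl}(M,L)\Bigr].
  \label{xiM}
\end{equation}
This is the analogue for the mean conductance of the length $\lambda_M$ in Eq.~(\ref{scalinglaw}), which is defined by averaging a logarithm.

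The conductivity on the scale $\ell$ is the conductance per square of a wide sample,
\begin{equation}
  \sigma(\ell)=\lim_{W\to\infty}\frac{\ell}{W}\,g(W,\ell).
  \label{sigma}
\end{equation}
The limit exists by Sec.~\ref{sec:pictures}. We also need the sum of the conductivity over scales,
\begin{equation}
  U(\ell)=1+2\sum_{k=1}^{\ell}\frac{\sigma(k)}{k}.
  \label{U}
\end{equation}
For a scale-independent conductivity $U(\ell)$ grows like $\ln\ell$.

\section{Finite-Size Scaling}
\label{sec:fss}

The main result holds for every distribution of the $R_v$. Let $\ell$ and $n$ be positive integers, assume $\sigma(\ell)>0$, and put
\begin{equation}
  q(\ell)=\frac{\sigma(3\ell)^2}{144\,\sigma(\ell)\,U(\ell)}.
  \label{q}
\end{equation}
Then
\begin{equation}
  g(W,L)\ \ge\ 2\,U(\ell)\,q(\ell)^n
  \qquad\text{for } W\ge400\ell,\quad L\le2n\ell .
  \label{main}
\end{equation}
The same bound holds for $g_{\rm cyl}(W,L)$. In particular,
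\begin{equation}
  \xi_M\ \ge\ \frac{2\ell}{\ln[1/q(\ell)]}\qquad\text{for } M\ge400\ell .
  \label{mainxi}
\end{equation}

For a self-dual network we show in the Appendix that
\begin{equation}
  \sigma(\ell)\ge10^{-6}\qquad\text{for all }\ell\ge1 .
  \label{sigmamin}
\end{equation}
Together, Eqs.~(\ref{main}) and (\ref{sigmamin}) have the following consequence, which needs no further assumption. \emph{For every self-dual network there are infinitely many even widths $W$ such that, for all $L$,}
\begin{align}
  g_{\rm cyl}(W,L)\ \ge\ g(W,L)\ &\ge\ (\ln W)^{-3-600L/W},
  \label{resultg}\\
  \xi_W\ &\ge\ \frac{W}{600\,\ln\ln W}.
  \label{resultxi}
\end{align}

The restriction to a sequence of widths disappears if the critical conductivity is bounded, as the scaling theory takes it to be. It is enough that
\begin{equation}
  \sigma(\ell)\le C(\ln\ell)^A\qquad(\ell\ge2)
  \label{polylog}
\end{equation}
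for some constants $C$ and $A\ge0$. Then, for all sufficiently large $W$ and all $L$,
\begin{equation}
  g(W,L)\ge(\ln W)^{-(2A+2)(1+201L/W)},\qquad
  \xi_W\ge\frac{W}{402(A+1)\ln\ln W},
  \label{resultall}
\end{equation}
with $W$ even in the second bound. No attempt has been made to optimize the numerical constants.

\section{Sum over Pictures}
\label{sec:pictures}

\subsection{Positive Weights}

We first recall the construction of Bettelheim, Gruzberg, and Ludwig (2012), including its convergence. Split the direct sum $s$ of the node matrices of $\Omega$ into blocks for incoming leads ($i$), outgoing leads ($o$), and internal links ($E$). With $z={\rm diag}(z_e)$,
\begin{equation}
  S=s_{oi}+s_{oE}\,z\,(1-s_{EE}z)^{-1}s_{Ei}.
  \label{Smatrix}
\end{equation}
For $|z_e|<1$ the geometric series converges. If $\psi_e$ is the amplitude that an incoming vector $\phi$ produces at the beginning of link $e$, current conservation gives
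\begin{equation}
  \|S\phi\|^2=\|\phi\|^2-\sum_e(1-|z_e|^2)\,|\psi_e|^2 .
\end{equation}
Thus $S$ is bounded and analytic in the $z_e$. The polynomial $\det(1-s_{EE}z)$ equals one at $z=0$, so it is nonzero for almost all phases, and there $S$ is unitary. The Fourier series of $S$ in the phases is therefore its Taylor series,
\begin{equation}
  S_{ba}=\sum_{m}c_{(a,b,m)}\prod_e z_e^{m_e}.
  \label{fourier}
\end{equation}
The coefficient $c_{(a,b,m)}$ is the finite sum of the node amplitudes of all walks from $a$ to $b$ that use each internal link $e$ exactly $m_e$ times.

A triple $p=(a,b,m)$ that is realized by some walk is called a \emph{picture}. All walks of a picture visit the same nodes, and $c_p$ depends only on the matrices of these nodes. The weight
\begin{equation}
  w(p)=\overline{|c_p|^2}
\end{equation}
is hence the same in every sample in which $p$ occurs. By Parseval's identity,
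\begin{equation}
  \overline{|S_{ba}|^2}=\sum_{p:\,a\to b}w(p).
  \label{parseval}
\end{equation}
Every picture of a rectangle is also a picture of the cylinder. This proves $g_{\rm cyl}(W,L)\ge g(W,L)$.

\subsection{Restriction}

Unitarity and Eq.~(\ref{parseval}) show that the pictures starting on a given lead have total weight one. So do the pictures ending on a given lead.

Let $\Omega'\subset\Omega$, and call a lead of $\Omega'$ \emph{new} if it is an internal link of $\Omega$. For an incoming lead $a$ of both samples,
\begin{equation}
  \sum_{\substack{p\text{ in }\Omega,\text{ from }a\\ p\text{ visits }\Omega\setminus\Omega'}}w(p)
  \ =\
  \sum_{\substack{p\text{ in }\Omega',\text{ from }a\\ \text{to a new lead}}}w(p).
  \label{restriction}
\end{equation}
Indeed, both sides equal one minus the weight of the pictures from $a$ that stay in $\Omega'$ and end on a lead of $\Omega$. The same identity holds with the roles of beginning and end exchanged.

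Taking for $\Omega'$ the lower rows of a rectangle, we see from Eq.~(\ref{restriction}) that $g(W,L)$ does not increase with $L$.

\subsection{Bridges}

A \emph{bridge} of height $k$ is a picture that enters a row from below, visits only this row and the next $k-1$ rows, and leaves the last of them upward. Let $u(k)$ be the total weight of the bridges of height $k$ that start on a given link, and put $u(0)=1$. By symmetry (i), $u(k)$ does not depend on the link. Every second node of the bottom row has an incoming lead from below. Monotone convergence in the width therefore gives
\begin{equation}
  \sigma(k)=\tfrac12\,k\,u(k),\qquad U(\ell)=\sum_{k=0}^{\ell}u(k).
  \label{sigmau}
\end{equation}
Since $g(W,L)$ does not increase with $L$, we have
\begin{equation}
  u(k+1)\le u(k),\qquad \ell\,u(\ell)\le U(\ell).
  \label{monotone}
\end{equation}

A bridge in rows $1,\dots,k$ has a \emph{cut} at height $y$ if the multiplicities of all links between rows $y$ and $y+1$ add up to one. Each of its walks then consists of a part below the cut followed by a part above it. The coefficient $c_p$ is the product of the coefficients of two bridges, and these depend on disjoint sets of nodes. The weights consequently multiply. Conversely, any bridge can be continued by any bridge that starts on its exit link. The bridges of height $k$ from a given link with cuts at $y_1<\dots<y_r$ thus have total weight
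\begin{equation}
  u(y_1)\,u(y_2-y_1)\cdots u(k-y_r).
  \label{renewal}
\end{equation}
Further cuts are not excluded in this count.

\subsection{Lateral Extent}

The bridges control all pictures that travel far. Let $\Omega$ be a rectangle with $m$ columns, and let $h$ and $r\ge1$ be integers. We claim that
\begin{equation}
  \sum_{\substack{p\text{ enters at a row }\le h\\ p\text{ visits a row }>h+r}}w(p)
  \ \le\ \lceil m/2\rceil\,u(r),
  \label{crossing}
\end{equation}
where $p$ may start on any side of $\Omega$. If the sum is not empty, remove the rows above $h+r$. By Eq.~(\ref{restriction}) the sum equals the weight of the pictures of the truncated rectangle that enter at a row $\le h$ and leave through its top. Next remove the rows $\le h$. By the reversed form of Eq.~(\ref{restriction}), this weight is at most that of the pictures which cross the remaining $r$ rows from bottom to top. These are bridges, and they start on at most $\lceil m/2\rceil$ links. This proves Eq.~(\ref{crossing}). By rotation it holds in all four directions.

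We use the horizontal version to confine the bridges. Consider the rows $1,\dots,k$, an even number $r$, and the $r/2$ incoming bottom leads in the columns $h-r+1,\dots,h$. A bridge from one of these leads that goes at least $2r$ columns to the right visits a column $>h+r$. By Eq.~(\ref{crossing}), applied to wider and wider rectangles, such bridges have total weight at most $k\,u(r)$. The weight is the same for each of the $r/2$ leads, so it is at most $2k\,u(r)/r$ per lead. The same holds to the left.

For $r=8k$ the two directions together account for a weight of at most $u(8k)/2\le u(k)/2$. Let the \emph{span} of a bridge be the difference between the largest and the smallest column it visits. We have shown that the bridges of span at most $32k$ have weight at least $u(k)/2$.

Let $d$ be the exit column minus the entrance column. Symmetry (ii), followed by a translation, maps the bridges of height $k$ one-to-one onto themselves. It preserves weight and span and changes the sign of $d$. Hence
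\begin{equation}
  \sum_{\substack{\text{span}\,\le\,32k\\ d\ge0}}w(p)
  \ =\sum_{\substack{\text{span}\,\le\,32k\\ d\le0}}w(p)
  \ \ge\ \tfrac14\,u(k).
  \label{steer}
\end{equation}

\section{Long Samples}
\label{sec:long}

\subsection{Junctions at Variable Heights}

We now prove Eq.~(\ref{main}). Since $g$ does not increase with $L$, it suffices to take $L=2n\ell$. Fix an incoming bottom lead in a column $x_0$ with $192\ell<x_0\le194\ell$. There are $\ell$ such leads.

Put $y_0=0$ and $y_n=2n\ell$, and let $\mathbf y=(y_1,\dots,y_{n-1})$ run over the $\ell^{\,n-1}$ sequences with
\begin{equation}
  2t\ell<y_t\le(2t+1)\ell,\qquad t=1,\dots,n-1.
\end{equation}
All differences $y_t-y_{t-1}$ lie between $\ell$ and $3\ell$. We call a bridge of height $2n\ell$ from the fixed lead \emph{admissible} for $\mathbf y$ if it has cuts at $y_1,\dots,y_{n-1}$ and each of the $n$ resulting pieces meets two conditions:

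(a) its span is at most $96\ell$;

(b) it has $d\le0$ if it starts to the right of $x_0$, and $d\ge0$ otherwise.

By induction, every piece starts within $96\ell$ columns of $x_0$. An admissible bridge therefore stays within $192\ell$ columns of $x_0$, and so lies inside the rectangle.

Let $N(p)$ be the number of sequences $\mathbf y$ for which $p$ is admissible. By Eqs.~(\ref{monotone}) and (\ref{steer}), the allowed choices of each piece have weight at least $u(3\ell)/4$, wherever the previous piece has ended. The weights multiply, and hence
\begin{equation}
  \sum_p w(p)\,N(p)\ \ge\ \ell^{\,n-1}\Bigl[\frac{u(3\ell)}{4}\Bigr]^{n}.
  \label{first}
\end{equation}
A single sequence $\mathbf y$ would give a factor of order $\sigma/\ell$ for each junction. This is the power-law loss mentioned in the Introduction. In Eq.~(\ref{first}) the sum over heights compensates for it, but a bridge may now be counted many times.

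To bound the overcounting, consider two sequences $\mathbf y$ and $\mathbf y'$. A bridge that is admissible for both has cuts at all $y_t$ and all $y'_t$. These cuts divide it into $n$ pieces of height at least $\ell$ and $n-1$ pieces of heights $|y_t-y_t'|<\ell$, where height zero means that the piece is absent. We drop conditions (a) and (b) and use Eqs.~(\ref{monotone}) and (\ref{renewal}). This gives
\begin{equation}
  \sum_p w(p)\,N(p)^2
  \ \le\ u(\ell)^n\prod_{t=1}^{n-1}\ \sum_{y_t,y_t'}u(|y_t-y_t'|)
  \ \le\ u(\ell)^n\,\bigl[2\ell\,U(\ell)\bigr]^{n-1}.
  \label{second}
\end{equation}

The Cauchy-Schwarz inequality now yields
\begin{equation}
  \sum_{p:\,N(p)>0}w(p)
  \ \ge\ \frac{\bigl[\sum_p w(p)N(p)\bigr]^2}{\sum_p w(p)N(p)^2}
  \ \ge\ \frac{2U(\ell)}{\ell}
  \left[\frac{\ell\,u(3\ell)^2}{32\,u(\ell)\,U(\ell)}\right]^{n}.
  \label{cs}
\end{equation}
By Eq.~(\ref{sigmau}) the last bracket is $q(\ell)$. Summing over the $\ell$ leads and using Eq.~(\ref{parseval}), we obtain Eq.~(\ref{main}).

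Equation (\ref{monotone}) shows that $q(\ell)\le1/32$. Letting $L\to\infty$ with $n=\lceil L/2\ell\rceil$ gives Eq.~(\ref{mainxi}).

\subsection{Self-Dual Point}

Let the network be self-dual. Under the hypothesis (\ref{polylog}), $U(\ell)$ is at most a constant times $(\ln\ell)^{A+1}$. Equations (\ref{q}) and (\ref{sigmamin}) then bound $q(\ell)$ from below by a constant times $(\ln\ell)^{-2A-1}$. Take $\ell=\lfloor W/400\rfloor$ and $n=\lceil L/2\ell\rceil$. For large $W$ we have
\begin{equation}
  q(\ell)\ge(\ln W)^{-2A-2},\qquad n\le1+201L/W,
\end{equation}
and Eq.~(\ref{resultall}) follows.

Without an upper bound on $\sigma$ we argue as follows. A large conductivity increases the overcounting, but it also increases the weight of the pieces. Only the ratio enters, since by Eq.~(\ref{monotone})
\begin{equation}
  q(\ell)\ \ge\ \frac1{32}\left[\frac{\ell\,u(3\ell)}{U(\ell)}\right]^2 .
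  \label{ratio}
\end{equation}
This ratio cannot be small on all scales, because $U$ diverges.

To make this precise, put $V_t=U(3^t)$. Equations (\ref{U}) and (\ref{sigmamin}) give $V_t\ge2\cdot10^{-6}\,t$. If $V_{t+1}\le(1+1/2t)V_t$ held for all large $t$, then $V_t$ would be $O(\sqrt t\,)$. Hence there are infinitely many $t$ with
\begin{equation}
  V_{t+2}-V_{t+1}\ \ge\ \frac{V_{t+1}}{2(t+1)} .
\end{equation}
For such a $t$ let $\ell=3^t$. The left side is the sum of $u(k)$ over $3\ell<k\le9\ell$, which is at most $6\ell\,u(3\ell)$. On the right side $V_{t+1}\ge U(\ell)$. Equation (\ref{ratio}) therefore gives
\begin{equation}
  q(3^t)\ \ge\ \frac{1}{4608\,(t+1)^2}.
\end{equation}
For $W=400\cdot3^t$ and large $t$ this exceeds $(\ln W)^{-3}$. With $n=\lceil L/2\ell\rceil\le1+200L/W$, Eq.~(\ref{main}) becomes Eq.~(\ref{resultg}), and Eq.~(\ref{resultxi}) follows from it.

\section{Discussion and Conclusions}
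\label{sec:conc}

The bounds can be set against the two forms of corrections to scaling that have been proposed. Suppose first that, for a fixed integer aspect ratio $K$, the critical conductance approaches its limit with a negative irrelevant exponent $y$, as in Huckestein (1995):
\begin{equation}
  g(W,KW)=g^*(K)+O(W^{-|y|}).
\end{equation}
Equation (\ref{resultg}) then forces $g^*(K)>0$, however large $K$ is. A lower bound that loses a power of $W$ at every junction does not give this conclusion.

Suppose next that
\begin{equation}
  \xi_M/M=\Lambda^*+o(1/\ln\ln M).
\end{equation}
This covers power-law corrections as well as corrections of order $1/\ln M$, the form advocated by Mu, Saberi, and Zirnbauer (2026). Equation (\ref{resultxi}) forces $\Lambda^*>0$ in both cases. A bound of order $M/\ln M$ would leave the second case undecided.

Since Eq.~(\ref{main}) does not use self-duality, it also says something about the plateaus. Suppose that the conductivity stays between two fixed positive constants on all scales up to $3\ell$. Then $q(\ell)$ is at least of order $1/\ln\ell$. The mean transmission of an infinitely wide sample consequently decays on a length that is at least of order $\ell/\ln\ln\ell$. The crossover length seen in finite-size data can thus exceed the true decay length by at most a doubly logarithmic factor.

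The results fall short of the full scaling law (\ref{scalinglaw}) in three respects.

First, the logarithms are not removed. For a classical random walk the probability of a cut in a macroscopic range of heights is itself of order $1/\ln\ell$ (Peres, 1996). This suggests that junctions along straight lines cannot do better.

Second, the bounds at all widths rely on Eq.~(\ref{polylog}), which we have not proved. Without it we obtain only a sequence of widths. We also give no upper bound on $\xi_M$.

Third, $\xi_M$ describes the mean conductance. It can be larger than the typical decay length, so the bounds do not carry over to $\lambda_M$.

Within these limits, the persistence of the critical conductance in long samples has been derived from the model. The only ingredients are current conservation, the random link phases, and the symmetries of the lattice.

\section*{Appendix: Conductivity at the Self-Dual Point}
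\addcontentsline{toc}{section}{Appendix: Conductivity at the Self-Dual Point}
\setcounter{equation}{0}
\renewcommand{\theequation}{A\arabic{equation}}

Here we prove Eq.~(\ref{sigmamin}). The argument is a finite-size form of the flow index of a local unitary matrix (Kitaev, 2006), which is an index of a pair of projections in the sense of Avron, Seiler, and Simon (1994). If the reflection from a sample is short-ranged, it carries an integer current along the edge. Self-duality would make this integer a half-integer.

Let $\Omega$ be the square $|i|,|j|\le4\ell$. Call a picture \emph{short} if all its nodes are at distance less than $2\ell$, in the maximum norm, from the node at which it enters. Let $S^0$ be the part of the series (\ref{fourier}) formed by the short pictures, and let $\alpha=\|S-S^0\|$ in the operator norm. By Parseval's identity, $\overline{\alpha^2}$ is at most the total weight of the pictures that are not short.

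Such a picture travels at least $2\ell$ in one of the four directions. Suppose that it enters at row $j_0$ and travels upward. Let $h$ be the multiple of $\ell$ with $h-\ell<j_0\le h$. The picture visits a row $>h+\ell$, and $h$ takes one of the seven values $-4\ell,\dots,2\ell$. Applying Eq.~(\ref{crossing}) with $\lceil m/2\rceil=4\ell+1\le5\ell$, we find
\begin{equation}
  \overline{\alpha^2}\le4\cdot7\cdot5\ell\,u(\ell)=280\,\sigma(\ell).
  \label{alphaup}
\end{equation}
We will show that $\alpha>1/30$ with probability at least $1/2$. Then $\sigma(\ell)\ge1/(280\cdot1800)>10^{-6}$.

The nodes $(0,\pm4\ell)$ are even, so their leads are outgoing. The incoming leads therefore split into a set $I_-$ attached to columns $i<0$ and a set $I_+$ attached to columns $i>0$. We divide the outgoing leads into four sets. The sets $O_-$ and $O_+$ are attached to columns $i\le-2\ell$ and $i\ge2\ell$, respectively. The remaining leads form a set $O_b$ on the bottom side and a set $O_t$ on the top side. The set $O_b$ has $2\ell-1$ elements. Writing $\chi(\cdot)$ for the projector on a set of leads, we define
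\begin{equation}
  \Pi=S\chi(I_-)S^\dagger,\qquad
  A_b^{\pm}=\chi(O_b)\,S^0\chi(I_\pm)S^{0\dagger}\chi(O_b),
\end{equation}
and $A_t^\pm$ in the same way. The matrix $\Pi$ is a projector of rank $|I_-|$. Let $n_b$ and $n_t$ be the numbers of eigenvalues above $1/2$ of $A_b^-$ and $A_t^-$.

Assume that $\alpha\le1/30$. No short picture leads from $I_-$ to $O_+$ or from $I_+$ to $O_-$. Hence
\begin{equation}
  \|\chi(O_+)\Pi\|\le\alpha,\qquad \|\chi(O_-)(1-\Pi)\|\le\alpha .
  \label{offdiag}
\end{equation}
For any projector $\chi$ we also have
\begin{equation}
  \|S^0\chi S^{0\dagger}-S\chi S^\dagger\|\le2\alpha+\alpha^2\le3\alpha .
  \label{threealpha}
\end{equation}
No incoming lead is connected by short pictures to both $O_b$ and $O_t$. The matrix $S^0\chi(I_-)S^{0\dagger}$ thus has no elements between these two sets.

Let $B$ be the block-diagonal matrix with the blocks $A_b^-$, $A_t^-$, the unit matrix on $O_-$, and zero on $O_+$. By Eq.~(\ref{offdiag}), the rows of $\Pi-B$ in $O_-\cup O_+$ form a matrix of norm at most $2\alpha$. The remaining entries in the corresponding columns obey the same bound. By Eq.~(\ref{threealpha}), the block on $O_b\cup O_t$ has norm at most $3\alpha$. Altogether $\|\Pi-B\|\le7\alpha\le7/30$.

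It follows that exactly $|I_-|$ eigenvalues of $B$ lie within $7/30$ of one, and that the others lie within $7/30$ of zero. Therefore
\begin{equation}
  n_b+n_t=|I_-|-|O_-| .
  \label{conserve}
\end{equation}
Equation (\ref{threealpha}) with $\chi=1$ gives $\|A_b^++A_b^--1\|\le1/10$. Since $7/30+1/10<1/2$, the matrix $A_b^+$ has exactly $2\ell-1-n_b$ eigenvalues above $1/2$.

Now let $\omega$ be a disorder configuration. Construct $\omega'$ by reflecting, in the column $i=0$, the node matrices in the rows $j<0$ and the phases of the links between these nodes. Everything else is left unchanged. By symmetry (iii) and independence, $\omega'$ has the same distribution as $\omega$.

Short pictures that end in $O_t$ visit only rows $j>0$, so $n_t(\omega')=n_t(\omega)$. Short pictures that end in $O_b$ visit only rows $j<0$. The matrix $A_b^-(\omega')$ is therefore $A_b^+(\omega)$ with the leads reflected.

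If both configurations had $\alpha\le1/30$, Eq.~(\ref{conserve}) would give $n_b(\omega')=n_b(\omega)$. The reflection would give $n_b(\omega')=2\ell-1-n_b(\omega)$. These two relations are incompatible, because $2\ell-1$ is odd. Thus $\alpha>1/30$ for at least one of $\omega$ and $\omega'$. The two events have equal probability, which must then be at least $1/2$. This completes the proof of Eq.~(\ref{sigmamin}).

\section*{References}

\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Asch, J., O. Bourget, and A. Joye, 2010, Ann. Henri Poincar\'e {\bf 11}, 1341.
\item Asch, J., O. Bourget, and A. Joye, 2012, J. Stat. Phys. {\bf 147}, 194.
\item Avron, J., R. Seiler, and B. Simon, 1994, J. Funct. Anal. {\bf 120}, 220.
\item Bettelheim, E., I. A. Gruzberg, and A. W. W. Ludwig, 2012, Phys. Rev. B {\bf 86}, 165324.
\item Chalker, J. T., and P. D. Coddington, 1988, J. Phys. C {\bf 21}, 2665.
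\item Duminil-Copin, H., and S. Smirnov, 2012, Ann. Math. {\bf 175}, 1653.
\item Germinet, F., A. Klein, and J. H. Schenker, 2007, Ann. Math. {\bf 166}, 215.
\item Gruzberg, I. A., A. W. W. Ludwig, and N. Read, 1999, Phys. Rev. Lett. {\bf 82}, 4524.
\item Hammersley, J. M., and D. J. A. Welsh, 1962, Q. J. Math. {\bf 13}, 108.
\item Huckestein, B., 1995, Rev. Mod. Phys. {\bf 67}, 357.
\item Kesten, H., 1963, J. Math. Phys. {\bf 4}, 960.
\item Kitaev, A., 2006, Ann. Phys. (N.Y.) {\bf 321}, 2.
\item Lee, D.-H., Z. Wang, and S. Kivelson, 1993, Phys. Rev. Lett. {\bf 70}, 4130.
\item Mu, S., A. A. Saberi, and M. R. Zirnbauer, 2026, arXiv:2606.21679.
\item Panati, G., C. Rojas-Molina, and V. Rossi, 2026, arXiv:2604.27194.
\item Peres, Y., 1996, Israel J. Math. {\bf 95}, 341.
\item Russo, L., 1978, Z. Wahrsch. Verw. Gebiete {\bf 43}, 39.
\item Seymour, P. D., and D. J. A. Welsh, 1978, Ann. Discrete Math. {\bf 3}, 227.
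\item Slevin, K., and T. Ohtsuki, 2009, Phys. Rev. B {\bf 80}, 041304.
\item von Klitzing, K., G. Dorda, and M. Pepper, 1980, Phys. Rev. Lett. {\bf 45}, 494.
\end{list}

\end{document}
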